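# Moduli stacks of smooth and proper dg categories

Claude

*Autonomous unpublished manuscript*

## Introduction

This paper constructs algebraic moduli for arbitrary smooth and proper dg categories. We define polarizations of such categories and prove that they always exist (Theorem A). Polarized categories form an Artin stack, étale over the stack of ordinary finite-dimensional algebras (Theorem B). After adjoining exceptional objects, every category lies in a geometric open substack of the stack of all categories (Theorem C), and every family of finite type becomes versal (Theorem D).

The introduction gives the context, then the results and their limits, and last the plan.

### 0.1 Context

**From linear categories to dg categories.** Infinitesimal deformations of linear and abelian categories are governed by Hochschild cohomology [LV]. Anel [A] made this theory global for finite-dimensional algebras and their module categories. Their moduli stacks are geometric, and their tangent complexes are truncated Hochschild complexes. He asked for a derived stack that accounts for the whole complex, and for a stack of dg categories. Toën [T1, Question 4.5] asked whether the derived stack $\mathbf{Cat}$ of smooth and proper dg categories is locally geometric.

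**Algebraization.** Several of Artin's conditions are known. Smooth and proper dg algebras are defined over finitely generated rings [T3], and those of bounded complexity occur in one affine family [T2]. The diagonal is representable [TV], [AT].

The obstacle is that formal deformations need not be algebraizable. Anel and Toën point out, following a remark of Lurie, that this prevents the stack from being algebraic [AT]. For schemes, one removes the same obstacle by fixing an ample line bundle. There are analogues for abelian categories with an ample sequence [VdB] and for categories with a full exceptional collection [AOU]. A general smooth and proper category comes with neither.

### 0.2 Results

We say *saturated* for smooth and proper. A *finite* algebra over a ring $R$ is an ordinary associative algebra that is a finitely generated projective $R$-module. It is *directed* if it is the algebra of a strong exceptional collection.

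**Polarizations.** Let $B$ be a smooth finite algebra and $F:\mathrm{Perf}(B)\to\mathcal C$ a functor to a saturated category, with right adjoint $F^!$. Its *twist* is
$$T=\mathrm{cone}(FF^!\to\mathrm{id}).$$
We call $F$ a *polarization* when $T$ sits in sufficiently negative degrees (Definition 2.1).

**Theorem A** (Theorem 2.5). *Let $\mathcal C$ be a saturated category over any commutative ring. For each $k\ge1$ there are a directed algebra $B$ and a functor $\mathrm{Perf}(B)\to\mathcal C$ with twist $\mathrm{id}[2k]$. In particular, $\mathcal C$ has a polarization.*

**Geometricity.** Let $\mathbf{Pol}$ be the derived stack of triples $(\mathcal C,B,F)$ with $F$ a polarization. Let $\mathbf{Ass}$ be the derived stack of finite algebras. Its classical truncation $t_0\mathbf{Ass}$ is the stack of algebras of [A].

**Theorem B** (Theorem 3.3). *The derived stack $\mathbf{Pol}$ is geometric. Its truncation is an Artin 1-stack, locally of finite presentation over $\mathbb Z$, and $t_0\mathbf{Pol}\to t_0\mathbf{Ass}$ is étale.*

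So the stack of finite-dimensional algebras serves, étale locally, as a Hilbert scheme for all saturated categories. Every deformation of $B$ induces an algebraic deformation of $\mathcal C$, and every family of saturated categories over an affine scheme arises in this way.

**Tangent.** The polarization can be absorbed into the category, by gluing $\mathcal C$ and $\mathrm{Perf}(B)$ along $F$.

**Theorem C** (Theorem 3.6). *There is an open substack $\mathbf{Cat}^\circ\subset\mathbf{Cat}$ with the following properties.*

1. *It is geometric and locally of finite presentation. Its tangent complex at $\mathcal D$ is the whole shifted Hochschild complex $HH^\bullet(\mathcal D)[2]$.*
2. *For every saturated category $\mathcal C$ over a commutative ring $R$, there is a category $\mathcal D=\langle\mathcal C,E_1,\dots,E_r\rangle$ in $\mathbf{Cat}^\circ(R)$, where the $E_i$ form a strong exceptional collection.*

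The question of Anel and Toën therefore has a positive answer for every saturated category, once exceptional objects may be added.

**Versality.** One can also arrange that the enlarged category has no deformations outside the given family.

**Theorem D** (Theorem 4.2, Corollary 4.3). *If $R$ is a finitely generated ring, $\mathcal D$ can be chosen so that $\mathrm{Spec}\,R\to t_0\mathbf{Cat}^\circ$ is smooth. In particular, every saturated category over $\overline{\mathbb Q}$ or $\overline{\mathbb F}_p$ is the orthogonal of an exceptional collection in a saturated category with $HH^2=0$.*

**Earlier ideas.** Over a field, Lemmas 2.3 and 2.4 are close to Efimov's results on the Wall obstruction and on finite cell categories [E], which I know from memory. We prove the versions needed over an arbitrary ring. Their topological models are Mather's mapping torus trick [M] and Gersten's product formula [G].

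Lemma 3.1 adapts Seidel's argument that a composite of twists equal to a shift forces split generation [S]. Artin's criterion for étale spaces was applied to semiorthogonal decompositions in [BOR]. Chapter 4 uses the coordinates of von Staudt and von Neumann, in the spirit of the universality theorems of Mnëv and Vakil [V].

### 0.3 Developments

The exceptional objects in Theorem C cannot be omitted, by the remark of [AT] recalled above. The proof gives no useful bound on their number. We do not claim that $\mathbf{Pol}$ is separated or quasi-compact over $\mathbf{Ass}$. In particular, the results give no finiteness statement for Fourier–Mukai partners, which was one of the motivations in [A].

### 0.4 Plan

Chapter 1 states the known results that we use. Chapter 2 constructs polarizations. Chapter 3 proves geometricity and computes tangent complexes. Chapter 4 constructs versal families.

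## Notations

A *ring* used as a base is an ordinary commutative ring, and a *derived ring* is a simplicial commutative ring. Degrees are cohomological. Tensor products, Hom complexes, limits and colimits are derived. Stacks are for the étale topology, and *geometric* means $n$-geometric for some $n$ [HAG].

An *$R$-algebra* is an associative dg algebra. These form an $\infty$-category $\mathrm{Alg}_R$ with coproduct $*$. We put $A^e=A^{op}\otimes_RA$. An algebra is *proper* if it is perfect over $R$, and *smooth* if it is perfect over $A^e$. Over a derived ring, it is *finite* if its underlying module is a retract of some $R^n$.

A *category* is an $R$-linear dg category up to Morita equivalence. We take categories to be pretriangulated and idempotent complete. A *localization* is the functor to the idempotent completion of a Verdier quotient. Localizations are stable under composition, and on Ind-categories their right adjoints are fully faithful.

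A finite algebra $B$ over a ring is *directed* if $1=e_1+\dots+e_r$ for orthogonal idempotents with $e_iBe_i\cong R$ and $e_iBe_j=0$ for $i<j$. The modules $e_iB$ then form a full strong exceptional collection. The reduced bar resolution relative to $R^r$ is finite, so $B$ is smooth.

A *cell attachment* is a pushout along $R\langle x\rangle\to R$, $x\mapsto0$, where $x$ has any degree. A *finite cell algebra* is one obtained from $R$, up to equivalence, by finitely many cell attachments.

## 1. Stacks and dg categories

### 1.1 Saturated categories

**(S1)** A module over a saturated algebra is perfect if and only if it is perfect over $R$. Functors between saturated categories are given by perfect bimodules. Hence they have both adjoints, and their complexes of natural transformations are perfect over $R$. These constructions commute with base change [TV].

**(S2)** A saturated algebra over a ring is a compact object of $\mathrm{Alg}_R$, hence a retract of a finite cell algebra [TV]. A saturated algebra over a filtered colimit of rings is defined over one of them [T3].

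**(S3)** Being saturated is an étale local condition, and saturated categories satisfy étale descent [T4]. They form the derived stack $\mathbf{Cat}$.

**(S4)** The derived stack $\mathcal M_{\mathcal D}$ of objects of a saturated category $\mathcal D$ is locally geometric and locally of finite presentation. Its tangent complex at $P$ is $\mathrm{End}(P)[1]$. The open substack of objects without negative self-extensions is $n$-geometric, with $n$ independent of $\mathcal D$. See [TV], and [AG, §5] for derived bases.

### 1.2 Deformations

**(D1)** The symmetric monoidal $\infty$-category $\mathrm{Perf}(R)$ satisfies étale descent. It also commutes with the following limits of rings [SAG]:

- fibre products of two maps that are surjective on $\pi_0$;
- the Postnikov tower of a derived ring;
- the tower $R/\mathfrak m^n$ of a complete local noetherian ring.

The same then holds for algebra objects in $\mathrm{Perf}(R)$, that is, for proper algebras and their morphisms.

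**(D2)** Let $B\to A$ be a map of algebras and $N$ an $A$-bimodule. The space of algebra sections of $A\oplus N\to A$ under $B$ is
$$\mathrm{Map}_{A^e}\big(\mathrm{fib}(A\otimes_BA\to A),\,N\big).$$
This is the relative form of [HA, Theorem 7.3.5.1].

### 1.3 Criteria of geometricity

**(G1)** (Artin; [HR, Theorem 11.3].) Let $X$ be a stack in groupoids over an excellent scheme $S$. Suppose that $X$ commutes with filtered colimits of rings, and that $X(R)\to X(R/\mathfrak m)$ is an equivalence for every complete local noetherian $R$ over $S$. Then $X$ is an algebraic stack, étale over $S$.

**(G2)** (Lurie; [HAG, Theorem C.0.9].) A derived stack is geometric if its truncation is geometric, it has a cotangent complex, it is infinitesimally cartesian, and it commutes with Postnikov towers.

**(G3)** ([HAG, §1.3.4].) The target of an $n$-representable smooth surjection from a geometric stack is geometric.

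### 1.4 Finite algebras

The derived stack $\mathbf{Ass}$ is geometric [HAG, §2.2.6]. Its truncation is the disjoint union of the quotients by $GL_n$ of the schemes of structure constants [A].

**Lemma 1.1.** *Smooth algebras form an open substack of $\mathbf{Ass}$.*

*Proof.* Let $\Omega_n$ be the $n$-th syzygy of the bar resolution of a finite algebra $B$. It is finite projective over $R$ and commutes with base change. The algebra $B$ is smooth exactly when $\Omega_n$ is a projective bimodule for large $n$. This can be tested over $\pi_0R$, so assume that $R$ is a ring.

The bimodule sections of $B^e\otimes_R\Omega_n\to\Omega_n$ form an affine scheme of finite presentation over $R$. It is formally smooth, because projectivity lifts along nilpotent ideals. So its image is open, and this image is the locus where $\Omega_n$ is projective. ∎

## 2. Polarizations

### 2.1 Definition

**Definition 2.1.** Let $\mathcal C$ be saturated over a derived ring $R$. A *polarization* of $\mathcal C$ consists of a smooth finite algebra $B$ and a functor $F:\mathrm{Perf}(B)\to\mathcal C$ whose twist $T$ satisfies, at each point $s$ of $\mathrm{Spec}\,\pi_0R$:

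- **(P1)** $\mathrm{Ext}^i(\mathrm{id},T_s)=0$ for $i\ge-1$;
- **(P2)** $\mathrm{Ext}^i(T_s,\mathrm{id})=0$ for $i\le3$.

Equivalently, the perfect complexes $\mathrm{Hom}(\mathrm{id},T)$ and $\mathrm{Hom}(T,\mathrm{id})$ have Tor-amplitude in degrees $\le-2$ and $\ge4$ respectively. Both conditions are open and stable under base change.

By (P1), the map $\mathrm{id}\to T$ is null. So $\mathrm{id}$ is a retract of $FF^!$, and $F(B)$ generates $\mathcal C$. Put $A=\mathrm{End}(F(B))$. Then $\mathcal C\simeq\mathrm{Perf}(A)$ and $F=-\otimes_BA$.

A polarized category is therefore the same thing as a map of algebras $B\to A$, with $B$ smooth and finite and $A$ saturated, such that the bimodule
$$T=\mathrm{cone}(A\otimes_BA\to A)$$
satisfies (P1) and (P2). We use both descriptions.

### 2.2 Finite cell algebras

In the rest of this chapter, $R$ is a ring.

**Lemma 2.2.** *A pushout of finite cell algebras is a finite cell algebra.*

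*Proof.* We have $D_1\sqcup_{D_0}D_2=(D_1*D_2)\sqcup_{D_0*D_0}D_0$. So it suffices to show that the fold map $D_0*D_0\to D_0$ is a finite composite of cell attachments. We argue by induction on the number of cells.

Let $D_0'=D_0\sqcup_{R\langle x\rangle}R$. Its fold map factors as
$$D_0'*D_0'\to D_0'\sqcup_{D_0}D_0'\to D_0'.$$
The first arrow is a pushout of the fold map of $D_0$. The second is a pushout of $R\sqcup_{R\langle x\rangle}R\to R$, whose source is free on one generator. ∎

For a pointed connected space $X$, put $A_X=A\otimes_RC_*(\Omega X;R)$.

**Lemma 2.3.** *If $A$ is a retract of a finite cell algebra, then $A_{S^{2k-1}}$ is a finite cell algebra for every $k\ge1$.*

*Proof.* Fix a category $\mathcal E$. For an algebra $D$, let $\mathcal N(D)$ be the space of functors $\mathrm{Perf}(D)\to\mathcal E$, that is, of pairs $(P\in\mathcal E,\ \alpha:D\to\mathrm{End}\,P)$. It lies over $\mathcal N(R)$. For $\mathcal E=\mathrm{Perf}(E)$, its fibre over the object $E$ is $\mathrm{Map}(D,E)$. So we can identify algebras by identifying these spaces over $\mathcal N(R)$, naturally in $\mathcal E$.

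We have $\mathcal N(A_X)=\mathrm{Map}(X,\mathcal N(A))$. Hence $X\mapsto A_X$ preserves pushouts of pointed connected spaces.

*The circle.* Choose a finite cell algebra $D$ and maps $s:A\to D$, $p:D\to A$ with $ps\simeq\mathrm{id}$. Put $e=sp$. The algebra $R[x^{\pm1}]$ is a finite cell algebra: adjoin $x$, a left inverse, a right inverse, and the two homotopies. Define $D_e$ as the pushout of
$$D\xleftarrow{\ \mathrm{fold}\ }D*D\xrightarrow{\ (\iota,\ \mathrm{Ad}_x\,\iota\,e)\ }D*R[x^{\pm1}],$$
where $\iota$ is the inclusion of $D$. By Lemma 2.2, it is a finite cell algebra.

A point of $\mathcal N(D_e)$ consists of $(P,\alpha)$, an automorphism $x$ of $P$, and a homotopy $\alpha\simeq\mathrm{Ad}_x\,\alpha e$. Thus $\mathcal N(D_e)$ is the equalizer of $\mathrm{id}$ and $e^*=p^*s^*$ on $\mathcal N(D)$.

For any maps of spaces $a:U\to V$ and $b:V\to U$, we have $\mathrm{Eq}(\mathrm{id},ba)\simeq\mathrm{Eq}(\mathrm{id},ab)$. Indeed, both classify points $u,v$ together with paths $au\simeq v$ and $bv\simeq u$. Since $s^*p^*\simeq\mathrm{id}$, we obtain
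$$\mathcal N(D_e)\simeq\mathrm{Map}(S^1,\mathcal N(A))$$
over $\mathcal N(R)$. So $A_{S^1}\simeq D_e$.

*Higher spheres.* The sphere $S^{2k+1}$ is the join of $S^{2k-1}$ and $S^1$, that is, the pushout of
$$S^{2k-1}\leftarrow S^{2k-1}\times S^1\to S^1.$$
Suppose that $A_{S^{2k-1}}$ is a finite cell algebra. By the case of the circle, so is $A_{S^{2k-1}\times S^1}=(A_{S^{2k-1}})_{S^1}$. Lemma 2.2 completes the induction. ∎

### 2.3 Directed algebras

Let $B$ be directed, and let $Z$ be a right $B$-module that is finite projective over $R$. The *one-point extension* $B[Z]$ is the directed algebra obtained by adding an object $E$ with
$$\mathrm{End}(E)=R,\qquad\mathrm{Hom}(B,E)=Z,\qquad\mathrm{Hom}(E,B)=0.$$
It is the tensor algebra of $Z$ over $B\times R$. So a functor $\mathrm{Perf}(B[Z])\to\mathcal E$ is the same as a functor $G:\mathrm{Perf}(B)\to\mathcal E$, an object $E'$, and a morphism $G(Z)\to E'$. We write $u:Z\to E$ for the universal morphism.

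**Lemma 2.4.** *For every finite cell algebra $D$, there are a directed algebra $B$, a localization $q:\mathrm{Perf}(B)\to\mathrm{Perf}(D)$, and an object $Y$ with $q(Y)\simeq D$.*

*Proof.* The statement is clear for $D=R$. Assume it for $D$, and let $D'$ be obtained by attaching a cell along a class $f:D[n]\to D$.

A functor out of $\mathrm{Perf}(D')$ is a functor $G$ out of $\mathrm{Perf}(D)$ together with a null-homotopy of $G(f)$. Equivalently, it is $G$ together with a retraction of $G(i)$, where $i:D\to\mathrm{cone}(f)$ is the canonical map.

Write $f$ as a roof $Y[n]\leftarrow Y'\to Y$, and let $Z$ be the cone of $Y'\to Y$. This gives $j:Y\to Z$ in $\mathrm{Perf}(B)$ with $q(j)\simeq i$.

*Step 1: we may assume that $Z$ is a module, finite projective over $R$.* Represent $Z$ by a complex $Z^a\to\dots\to Z^b$ of finite projective $B$-modules. Let $\Lambda$ be the directed algebra whose modules are the complexes of $R$-modules in degrees $a,\dots,b$. The chosen complex is a module $\widetilde Z$ over the directed algebra $B\otimes\Lambda$.

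The standard projective $\Lambda$-modules are $P_m=(R\xrightarrow{=}R)$ in degrees $m,m+1$, for $a\le m<b$, and $P_b=R$ in degree $b$. The object $B\otimes P_b$ is right orthogonal to the other $B\otimes P_m$, and its endomorphism algebra is $B$. Totalization kills $B\otimes P_m$ for $m<b$ and sends $B\otimes P_b$ to $B[-b]$. Hence
$$\mathrm{Tot}:\mathrm{Perf}(B\otimes\Lambda)\to\mathrm{Perf}(B)$$
is an essentially surjective localization, and $\mathrm{Tot}\,\widetilde Z\simeq Z$.

Using a roof again, lift $j$ to a morphism $\widetilde Y\to\widetilde Z$. Replace $B,q,Y,Z$ by $B\otimes\Lambda$, $q\circ\mathrm{Tot}$, $\widetilde Y$, $\widetilde Z$.

*Step 2: adjoining the retraction.* Let $\mathcal Q$ be the localization of $\mathrm{Perf}(B[Z])$ that kills $\ker q$ and the cone of $uj:Y\to E$. A functor out of $\mathcal Q$ consists of a functor $G$ out of $\mathrm{Perf}(D)$ and a morphism $G(\mathrm{cone}f)\to E'$ whose composite with $G(i)$ is invertible. This is the same as $G$ with a retraction of $G(i)$. By the Yoneda lemma, $\mathcal Q\simeq\mathrm{Perf}(D')$, and $Y$ is sent to $D'$. ∎

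### 2.4 Existence

**Theorem 2.5.** *Let $\mathcal C$ be saturated over a ring $R$, and let $k\ge1$. There are a directed algebra $B$ and a functor $F:\mathrm{Perf}(B)\to\mathcal C$ with twist $\mathrm{id}[2k]$. For large $k$, any such $F$ is a polarization.*

*Proof.* Write $\mathcal C=\mathrm{Perf}(A)$ and put $D=A_{S^{2k-1}}$. By (S2) and Lemmas 2.3 and 2.4, there is a localization $q:\mathrm{Perf}(B)\to\mathrm{Perf}(D)$ with $B$ directed. Let $F$ be $q$ followed by extension of scalars along the augmentation $D\to A$.

The right adjoint of $q$ on Ind-categories is fully faithful. So $FF^!$ is given by the bimodule
$$A\otimes_DA\simeq A\otimes_RC_*(S^{2k-1};R).$$
The counit is induced by the map from $S^{2k-1}$ to a point. Its cone is therefore $A[2k]$.

It follows that $\mathrm{Hom}(\mathrm{id},T)=HH^\bullet(\mathcal C)[2k]$ and $\mathrm{Hom}(T,\mathrm{id})=HH^\bullet(\mathcal C)[-2k]$. The complex $HH^\bullet(\mathcal C)$ is perfect, so (P1) and (P2) hold for large $k$. ∎

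## 3. Geometricity

### 3.1 Moduli of polarized categories

By (D1) and (S3), polarized categories form a derived stack $\mathbf{Pol}$. Let $\beta:\mathbf{Pol}\to\mathbf{Ass}$ send $B\to A$ to $B$. It factors through the open substack of Lemma 1.1. For a smooth finite algebra $B$ over some base, let $\mathbf{Pol}_B$ denote the corresponding base change of $\beta$.

#### Algebraization

A proper deformation of a saturated algebra need not be smooth. Condition (P1) excludes this.

**Lemma 3.1.** *Let $R\to R_0$ be one of the following maps:*

1. *$R\to\pi_0R$, for a derived ring $R$;*
2. *a surjection of rings with nilpotent kernel;*
3. *$R\to R/\mathfrak m$, for a complete local noetherian ring $R$.*

*Let $B\to A$ be a map of $R$-algebras, with $B$ smooth and finite and $A$ proper. If its base change $B_0\to A_0$ to $R_0$ is a polarized category, then so is $B\to A$.*

*Proof.* In each case, $R$ is the limit of a tower $\dots\to R_1\to R_0$, either the Postnikov tower or the adic tower. The fibre $J_n$ of $R_{n+1}\to R_n$ is an $R_0$-module concentrated in degrees $\le0$.

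Since $B$ is smooth, $A\otimes_BA$ is a perfect $A$-bimodule. So $T$ is perfect over $R$, and $T=\lim T\otimes_RR_n$. Hence $\mathrm{Hom}_{A^e}(A,T)$ is the limit of the complexes $\mathrm{Hom}_{A^e}(A,T\otimes_RR_n)$.

The bottom term of this tower is $\mathrm{Hom}_{A_0^e}(A_0,T_0)$. Since $A_0$ is smooth, its layers are
$$\mathrm{Hom}_{A_0^e}(A_0,T_0\otimes_{R_0}J_n)\simeq\mathrm{Hom}_{A_0^e}(A_0,T_0)\otimes_{R_0}J_n.$$
By (P1), all these complexes lie in degrees $\le-2$. The Milnor sequence then gives $H^0\mathrm{Hom}_{A^e}(A,T)=0$.

So $A\to T$ is null, and $A$ is a retract of the perfect bimodule $A\otimes_BA$. Thus $A$ is smooth. Conditions (P1) and (P2) now hold on an open subset that contains $\mathrm{Spec}\,R_0$, and in each case such a subset is everything. ∎

By the lemma, $\mathbf{Pol}_B$ inherits from (D1) the following properties of the functor of all proper algebras under $B$. It is infinitesimally cartesian, it commutes with Postnikov towers, and for every complete local noetherian $R$,
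$$\mathbf{Pol}_B(R)\simeq\lim_n\mathbf{Pol}_B(R/\mathfrak m^n).\tag{1}$$

#### Tangent

**Lemma 3.2.** *The morphism $\beta$ has a perfect cotangent complex. Its dual at $B\to A$ is $\mathrm{Hom}_{A^e}(T,A)[2]$.*

*Proof.* Let $B\to A$ be defined over a derived ring $R$, and let $M$ be a connective $R$-module. Let $\Phi(M)$ be the space of lifts of $A$ to $R\oplus M$, under the trivial extension of $B$.

We have $R\oplus M=R\times_{R\oplus M[1]}R$, so $\Phi(M)=\Omega\Phi(M[1])$. This is the space of endomorphisms of $A\otimes_R(R\oplus M[1])$ under $B$ that reduce to the identity of $A$. Such endomorphisms are automatically invertible. By adjunction, they are the $R$-algebra sections of $A\oplus(A\otimes_RM[1])\to A$ under $B$. By (D2),
$$\Phi(M)\simeq\mathrm{Map}_{A^e}\big(T[-1],A\otimes_RM[1]\big)\simeq\Omega^\infty\big(\mathrm{Hom}_{A^e}(T,A)[2]\otimes_RM\big).$$
The last step uses that $T$ is a perfect bimodule. These identifications are natural in $M$ and compatible with base change. ∎

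#### Geometricity

**Theorem 3.3.** *The stack $t_0\mathbf{Pol}$ is an Artin 1-stack, étale over $t_0\mathbf{Ass}$. The derived stack $\mathbf{Pol}$ is geometric.*

*Proof.* Let $B$ be a smooth finite algebra over a finitely generated ring. We check the hypotheses of (G1) for $t_0\mathbf{Pol}_B$.

*It takes values in groupoids.* Let $(\mathcal C,F)$ be a point over a ring. Its automorphisms are the autoequivalences $g$ of $\mathcal C$ equipped with an isomorphism $gF\simeq F$. The loop space of this space at the identity is the fibre of $\mathrm{Aut}(\mathrm{id})\to\mathrm{Aut}(F)$.

The fibre of the map of complexes
$$\mathrm{End}(\mathrm{id})\to\mathrm{End}(F)=\mathrm{Hom}(FF^!,\mathrm{id})$$
is $\mathrm{Hom}(T,\mathrm{id})$. By (P2), it has no cohomology in degrees $\le0$. So the loop space is contractible, and the automorphism group is discrete.

*It commutes with filtered colimits.* By (S2), saturated algebras and the maps between them do. Conditions (P1) and (P2) are open, so if they hold over the colimit, they hold at a finite stage.

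*It is invariant under complete local extensions.* Let $R'\to R$ be a square-zero extension of rings with ideal $J$. Then $R'=R\times_{R\oplus J[1]}R$. So each fibre of $\mathbf{Pol}_B(R')\to\mathbf{Pol}_B(R)$ is the space of paths between two points of
$$\Phi(J[1])=\Omega^\infty\big(\mathrm{Hom}_{A^e}(T,A)[3]\otimes_RJ\big).$$
By (P2), this complex lies in degrees $\ge1$, so the fibre is contractible. Together with (1), this gives $\mathbf{Pol}_B(R)\simeq\mathbf{Pol}_B(R/\mathfrak m)$ for every complete local noetherian $R$.

By (G1), the stack $t_0\mathbf{Pol}_B$ is algebraic and étale over the base. Since $t_0\mathbf{Ass}$ is an Artin stack locally of finite presentation over $\mathbb Z$, the first assertion follows.

Finally, $\mathbf{Ass}$ is geometric. The morphism $\beta$ has a cotangent complex, is infinitesimally cartesian, and commutes with Postnikov towers. So (G2) applies to $\mathbf{Pol}$. ∎

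We deduce a form of Grothendieck's existence theorem, together with its converse.

**Corollary 3.4.** *Let $R$ be a complete local noetherian ring. A compatible system of saturated categories $\mathcal C_n$ over the rings $R/\mathfrak m^n$ comes from a saturated category over $R$ if and only if it has a compatible system of polarizations.*

*Proof.* Necessity is Theorem 2.5. Conversely, let $(B_n,F_n)$ be compatible polarizations. The algebra $B=\lim B_n$ is finite over $R$, and it is smooth by Lemma 1.1. Now apply (1). ∎

### 3.2 Moduli up to equivalence

#### Chart

We use the usual correspondence between gluings and semiorthogonal decompositions [O].

Let $B$ be smooth and finite, let $\mathcal C=\mathrm{Perf}(A)$ be saturated, and let $F:\mathrm{Perf}(B)\to\mathcal C$ be any functor, given by a bimodule $N$. The *gluing* is the category $\mathcal D=\langle\mathcal C,\mathrm{Perf}(B)\rangle$ in which
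$$\mathrm{Hom}_{\mathcal D}(b,c)=0,\qquad\mathrm{Hom}_{\mathcal D}(c,b)=\mathrm{Hom}_{\mathcal C}(c,Fb).$$
It is $\mathrm{Perf}(\Gamma)$ for the triangular algebra $\Gamma=\Gamma_0\oplus N$, where $\Gamma_0=B\times A$. This algebra is proper. It is smooth because of the triangle
$$\Gamma\otimes_{\Gamma_0}N\otimes_{\Gamma_0}\Gamma\to\Gamma\otimes_{\Gamma_0}\Gamma\to\Gamma.$$
The category $\mathcal D$ has a marked object $P$, the free $B$-module.

Conversely, let $\mathcal D$ be saturated, and let $P$ be an object such that $B=\mathrm{End}(P)$ is smooth and finite. By (S1), the inclusion $\mathrm{Perf}(B)\to\mathcal D$ has a right adjoint. So $\mathcal D=\langle\mathcal C,\mathrm{Perf}(B)\rangle$ with $\mathcal C=P^\perp$. The category $\mathcal C$ is smooth because it is a localization of $\mathcal D$, and proper because it is a full subcategory. The right adjoint of $\mathcal C\to\mathcal D$ restricts to a functor $F:\mathrm{Perf}(B)\to\mathcal C$.

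These constructions are mutually inverse and commute with base change. In particular, gluing defines a morphism $\gamma:\mathbf{Pol}\to\mathbf{Cat}$.

**Proposition 3.5.** *The morphism $\gamma$ is $n$-representable for some $n$, and it is smooth.*

*Proof.* Let $\mathcal D$ be saturated over a derived ring $R$. By the correspondence above, $\mathbf{Pol}\times_{\mathbf{Cat}}\mathrm{Spec}\,R$ is the subfunctor of $\mathcal M_{\mathcal D}$ formed by the objects $P$ such that:

1. $\mathrm{End}(P)$ is finite;
2. this finite algebra is smooth;
3. the resulting functor $F$ satisfies (P1) and (P2).

The first condition is a condition of Tor-amplitude, so it is open. Given the first, the second is open by Lemma 1.1. Given both, the third is open.

By (S4), this open substack is $n$-geometric and locally of finite presentation. Its tangent complex $\mathrm{End}(P)[1]$ is a vector bundle placed in degree $-1$. So it is smooth over $R$. ∎

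#### Geometricity and tangent

Smooth morphisms are open, so the image of $\gamma$ is an open substack. We call it $\mathbf{Cat}^\circ$.

**Theorem 3.6.** *The stack $\mathbf{Cat}^\circ$ is geometric and locally of finite presentation. Its tangent complex at $\mathcal D$ is $HH^\bullet(\mathcal D)[2]$. Every saturated category $\mathcal C$ over a ring $R$ occurs in a decomposition $\mathcal D=\langle\mathcal C,E_1,\dots,E_r\rangle$, with $\mathcal D\in\mathbf{Cat}^\circ(R)$ and $(E_i)$ a strong exceptional collection.*

*Proof.* Geometricity follows from Theorem 3.3, Proposition 3.5 and (G3).

The loop stack of $\mathbf{Cat}^\circ$ at $\mathcal D$ is the stack of autoequivalences of $\mathcal D$. It is the open substack of invertible bimodules in $\mathcal M_{\mathcal D^{op}\otimes\mathcal D}$. By (S4), its tangent complex at the identity is $HH^\bullet(\mathcal D)[1]$. So the tangent complex of $\mathbf{Cat}^\circ$ is $HH^\bullet(\mathcal D)[2]$.

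In particular, the cotangent complex is perfect. The truncation is locally of finite presentation, because it has the smooth cover $t_0\mathbf{Pol}$. Hence $\mathbf{Cat}^\circ$ is locally of finite presentation.

For the last assertion, glue along the polarization of Theorem 2.5 and take $E_i=e_iB$. ∎

## 4. Versal families

In this chapter $R$ is a nonzero finitely generated ring. By Theorem 3.3, it is enough to make the ordinary algebra $B$ versal. We do so by recording a presentation of $B$ over $\mathbb Z$ in a configuration of submodules of $B^3$.

### 4.1 Versal directed algebras

**Proposition 4.1.** *Let $B$ be a directed $R$-algebra. There are a directed $R$-algebra $B^+$ and an idempotent $e$ with $eB^+e\cong B$, such that the classifying map $\mathrm{Spec}\,R\to t_0\mathbf{Ass}$ of $B^+$ is smooth.*

*Proof.* First replace $B$ by its one-point extension $B[B]$. Then the last idempotent $e_r$ is such that every $e_rBe_i$ has positive rank at every point.

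*A presentation.* As an associative ring, $B$ is finitely presented. Write each relation as an equality between two sums of monomials. Let $X\subset B$ be the finite set consisting of $0$, $1$, the generators, the values of the initial segments of these monomials, and the values of the partial sums.

Let $\eta$ be a map from $X$ to an associative ring such that
$$\eta(0)=0,\qquad\eta(1)=1,\qquad\eta(\lambda a+\mu)=\eta(\lambda)\eta(a)+\eta(\mu)\tag{2}$$
whenever $\lambda$, $a$, $\mu$ and $\lambda a+\mu$ lie in $X$. Then $\eta$ extends to a ring homomorphism on $B$.

*The configuration.* Let $V$ be the free right $B$-module with basis $u,v,w$. For $a,b,\lambda,\mu\in X$, consider the submodules
$$p(a,b)=(u+va+wb)B,\qquad q(\lambda)=(v+w\lambda)B,\qquad q_\infty=wB,$$
$$\ell(\lambda,\mu)=p(0,\mu)\oplus q(\lambda),\qquad m(a)=p(a,0)\oplus q_\infty,\qquad\ell_\infty=q(0)\oplus q_\infty.$$
They are free direct summands of $V$, and they satisfy
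$$q(\lambda)\subset\ell_\infty,\qquad p(a,b)\subset m(a),\qquad p(a,b)\subset\ell(\lambda,\mu)\ \text{ if }b=\lambda a+\mu.\tag{3}$$
Let $\Pi$ be the set of these submodules, together with $\tau=V$.

Define an $R$-linear category with objects $\Pi\sqcup\{\omega\}$ by
$$\mathrm{Hom}(\pi,\rho)=B\ \text{ if }\pi\supset\rho,\qquad\mathrm{Hom}(\pi,\omega)=\pi,\qquad\mathrm{End}(\omega)=R.$$
All other Hom modules are zero. Composition is given by multiplication in $B$ and by its right action on $V$. Let $B^+$ be the algebra of this category. It is directed, and $\mathrm{End}(\tau)=B$.

*The shape of a deformation.* Both $\mathrm{Spec}\,R$ and $t_0\mathbf{Ass}$ are locally of finite type over $\mathbb Z$. So smoothness can be tested on a surjection $R'\to R''$ of local Artin rings. Suppose given a map $R\to R''$ and a finite $R'$-algebra $\mathfrak B$ lifting $B^+\otimes_RR''$. We must lift the map to $R\to R'$ and find an isomorphism $B^+\otimes_RR'\cong\mathfrak B$ that lifts the identity.

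Lift the idempotents, and view $\mathfrak B$ as a category with the same objects. Its Hom modules are finite free over $R'$. Put $B'=\mathrm{End}(\tau)$ and $V'=\mathrm{Hom}(\tau,\omega)$. For each $\pi\in\Pi$, choose $t_\pi\in\mathrm{Hom}(\tau,\pi)$ lifting $1$. By Nakayama's lemma:

- $b\mapsto t_\pi b$ identifies $B'$ with $\mathrm{Hom}(\tau,\pi)$;
- for $\pi\supset\rho$, composition with $t_\pi$ identifies $\mathrm{Hom}(\pi,\rho)$ with $\mathrm{Hom}(\tau,\rho)\cong B'$;
- composition with $t_\pi$ identifies $\mathrm{Hom}(\pi,\omega)$ with a $B'$-submodule $\pi'\subset V'$.

Under these identifications, composition is multiplication. So $\mathfrak B$ is built from $B'$, $V'$ and the $\pi'$ exactly as $B^+$ is built from $B$, $V$ and the $\pi$. Each inclusion $\rho\subset\pi$ gives an inclusion $\rho'\subset\pi'$. Any lift of the given basis of $\pi$ is a $B'$-basis of $\pi'$.

*Coordinates.* Choose generators $u',v',w'$ of $p(0,0)'$, $q(0)'$, $q_\infty'$ lifting $u,v,w$. They form a basis of $V'$. After multiplying $v'$ and $w'$ by units that lift $1$, we may assume that $u'+v'+w'$ generates $p(1,1)'$.

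By the first inclusion in (3), $q(\lambda)'$ has a generator $v'+w'\sigma(\lambda)$. By the second, $p(a,b)'$ has a generator
$$u'+v'\xi(a)+w'\eta(a,b),$$
where $\xi(a)$ does not depend on $b$. The elements $\sigma(\lambda)$, $\xi(a)$, $\eta(a,b)$ lift the images of $\lambda$, $a$, $b$. Our choices give
$$\sigma(0)=\xi(0)=\eta(0,0)=0,\qquad\xi(1)=\eta(1,1)=1.$$
The third inclusion gives
$$\eta(a,b)=\sigma(\lambda)\xi(a)+\eta(0,\mu)\qquad\text{if }b=\lambda a+\mu.$$

Taking $\lambda=0$ shows that $\eta(a,b)$ depends only on $b$; write it $\eta(b)$. Taking $(a,\mu)=(1,0)$ gives $\sigma=\eta$. Taking $(\lambda,\mu)=(1,0)$ then gives $\xi=\eta$. So $\eta$ satisfies (2). It extends to a ring homomorphism $\eta:B\to B'$ lifting $B\to B\otimes_RR''$.

*Conclusion.* The centre of $B'$ is $R'$. Indeed, after lifting the idempotents $e_i$, a central element has the form $\sum c_ie_i$ with $c_i\in R'$. Each $e_rB'e_i$ is a nonzero free module, so $c_i=c_r$.

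By Nakayama's lemma, $\eta(B)$ spans $B'$ over $R'$. So $\eta(R)$ is central, and $\eta$ restricts to a map $R\to R'$ lifting $R\to R''$. The induced map $B\otimes_RR'\to B'$ is an isomorphism, since it is one over $R''$. With the basis $u',v',w'$, it carries each $\pi\otimes_RR'$ onto $\pi'$. This gives the required isomorphism $B^+\otimes_RR'\cong\mathfrak B$. ∎

### 4.2 Versal categories

**Theorem 4.2.** *Let $\mathcal C$ be saturated over a finitely generated ring $R$. There is $\mathcal D=\langle\mathcal C,E_1,\dots,E_r\rangle$ in $\mathbf{Cat}^\circ(R)$, with $(E_i)$ a strong exceptional collection, whose classifying map $\mathrm{Spec}\,R\to t_0\mathbf{Cat}^\circ$ is smooth.*

*Proof.* Take a polarization $(B,F)$ from Theorem 2.5, and take $(B^+,e)$ from Proposition 4.1. The functor
$$G:\mathrm{Perf}(B^+)\to\mathrm{Perf}(B),\qquad M\mapsto Me,$$
has a fully faithful left adjoint. So its right adjoint is also fully faithful, and $GG^!\simeq\mathrm{id}$. Hence $FG$ has the same twist as $F$, and $(B^+,FG)$ is a polarization of $\mathcal C$.

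It defines a map $\mathrm{Spec}\,R\to t_0\mathbf{Pol}$. The composite with the étale morphism $t_0\beta$ is smooth, so this map is smooth. Its composite with the smooth morphism $t_0\gamma$ classifies the required category $\mathcal D$. ∎

**Corollary 4.3.** *Let $K$ be an algebraic closure of a prime field, and let $\mathcal C$ be saturated over $K$. There is a saturated category $\mathcal D=\langle\mathcal C,E_1,\dots,E_r\rangle$, with $(E_i)$ a strong exceptional collection, such that $HH^2(\mathcal D)=0$.*

*Proof.* By (S2), $\mathcal C$ is defined over a finitely generated subring $R\subset K$. Apply Theorem 4.2 over $R$, and let $\mathcal D$ be the fibre over $K$.

By Theorem 3.6, the group $HH^2(\mathcal D)$ classifies the deformations of $\mathcal D$ over $K[\varepsilon]$. By smoothness, each deformation is induced by a lift $R\to K[\varepsilon]$ of the inclusion $R\subset K$. Since $K$ is separable algebraic over its prime field, the only such lift is the constant one. So every deformation is trivial. ∎

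### 4.3 Final diagram

$$\begin{array}{ccccc}
\mathbf{Ass}&\xleftarrow{\quad\beta\quad}&\mathbf{Pol}&\xrightarrow{\quad\gamma\quad}&\mathbf{Cat}^\circ\subset\mathbf{Cat}\\
&&\big\downarrow&&\\
&&\mathbf{Cat}&&
\end{array}$$

The vertical arrow forgets the polarization, and it is essentially surjective over every ring. The morphism $\beta$ has tangent complex $\mathrm{Hom}(T,\mathrm{id})[2]$ and is étale on truncations. The morphism $\gamma$ has tangent complex $B[1]$ and is a smooth cover of the open substack $\mathbf{Cat}^\circ$.
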